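\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\pa{\partial}
\def\e{\varepsilon}
\def\la{\lambda}
\def\La{\Lambda}
\def\s{\sigma}
\def\vt{\vartheta}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\cR{\mathcal R}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\cY{\mathcal Y}
\def\Err{\mathrm{Err}}

\title[Universality of the type II blow up speed]{Universality of the type II blow up speed for energy critical waves with smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

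\begin{abstract}
We prove that every $k$-equivariant wave map into the sphere, $k\geq2$, which has smooth finite energy data and blows up at a finite time $T$ concentrates its outermost bubble at the speed
$$\la(t)=(c_*+o(1))\frac{T-t}{|\log(T-t)|^{\frac1{2k-2}}},$$
where $c_*$ is explicit. There is no restriction on the energy or on the number of bubbles. The same law, with $2k-2=N-4$, holds for all radial type II blow up solutions with smooth data of the focusing energy critical wave equation in dimension $N=6$, and for those with one bubble when $N\geq7$. It also governs bubbling for the radial Yang--Mills equation. Finally, for every $N\geq5$ we construct $\mathcal C^\infty$ data which blow up at this speed, as conjectured by Hillairet and Rapha\"el.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

Consider radial solutions of the focusing energy critical wave equation
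\begin{equation}\label{nlw}
\pa_{tt}u-\Delta u-|u|^{\frac4{N-2}}u=0,\qquad (t,x)\in\RR\times\RR^N,
\end{equation}
whose ground state is
$$W(r)=\Big(1+\frac{r^2}{N(N-2)}\Big)^{-\frac{N-2}2}.$$
A blow up at time $T<\infty$ is of type II if the solution stays bounded in $\dot H^1\times L^2$. The shape of such a singularity is known. By the soliton resolution theorems of Duyckaerts, Kenig and Merle \cite{DKM} for odd $N$, and of Jendrej and Lawrie \cite{JL1} for all $N\geq4$, there are $J\geq1$, signs $\iota_j$ and scales $\la_J(t)\ll\dots\ll\la_1(t)\ll T-t$ such that
\begin{equation}\label{resolution}
\Big(u(t)-\sum_{j=1}^J\iota_j\la_j^{-\frac{N-2}2}W\big(\tfrac{\cdot}{\la_j}\big),\ \pa_tu(t)\Big)\quad\text{converges in }\dot H^1\times L^2\text{ as }t\to T.
\end{equation}

This does not determine the speed of concentration. In the energy space, continua of speeds have been obtained for $N=3,4,5$, see \cite{KSTwave,J,Sam}. Smooth data are expected to be much more rigid. Hillairet and Rapha\"el \cite{HR} constructed $\mathcal C^\infty$ type II solutions for $N=4$. They asked for a general bound on the speed of smooth solutions with energy close to that of $W$, and they conjectured that for each $N\geq5$ there are solutions near $W$ with
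\begin{equation}\label{conj}
\la(t)\sim c_N\frac{T-t}{|\log(T-t)|^{\frac1{N-4}}}.
\end{equation}
We prove this conjecture. For $N\geq6$ we also show that no other speed is possible for one bubble and smooth data.

\subsection{On the wave map and Yang--Mills problems}

With $k=\frac{N-2}2$ and $\psi=r^ku$, equation \eqref{nlw} takes the form
\begin{equation}\label{eq}
\pa_{tt}\psi-\pa_{rr}\psi-\frac{\pa_r\psi}r+\frac{g(\psi)}{r^2}=0 .
\end{equation}
So do the equations for $k$-equivariant wave maps $\RR^{1+2}\to\mathbb S^2$ and for radial Yang--Mills fields on $\RR^{1+4}$. We treat the three models together. Their nonlinearities and stationary solutions $Q$ are
$$
\begin{array}{llll}
\text{(NLW)}& k=\frac{N-2}2\geq\frac32,& g(\psi)=k^2\psi-|\psi|^{2/k}\psi,& Q=r^kW,\\[3pt]
\text{(WM)}& k\in\mathbb N,\ k\geq2,& g(\psi)=\frac{k^2}2\sin2\psi,& Q=2\arctan r^k,\\[3pt]
\text{(YM)}& k=2,& g(\psi)=-2\psi(1-\psi^2),& Q=\frac{r^2-1}{r^2+1}.
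\end{array}
$$
A \emph{vacuum} is a number $v$ with $g(v)=0$ and $g'(v)=k^2$. The conserved energy is $E=\int e\,rdr$, where $e=\frac12(\psi_t^2+\psi_r^2)+G(\psi)/r^2$, $G'=g$, and $G$ vanishes at the vacua. Put $\bar Q=Q-Q(\infty)$. There are constants $\kappa_0,\kappa_\infty\neq0$ such that
\begin{equation}\label{tails}
Q(r)-Q(0)=\kappa_0r^k(1+O(r^2))\ \text{ at }0,\qquad \bar Q(r)=\kappa_\infty r^{-k}(1+O(r^{-2}))\ \text{ at }\infty .
\end{equation}

We say that a finite energy solution \emph{blows up at time $T$ with $J$ bubbles} if there are vacua $v_0,\dots,v_J$, signs $\iota_j$ and continuous scales $\la_j(t)$ with the following two properties. Each $Q^j=v_{j-1}+\iota_j\bar Q$ is a stationary solution with $Q^j(0)=v_j$, and
\begin{equation}\label{delta}
\delta(t)=\Big\|\Big(\psi-v_0-\sum_{j=1}^J\iota_j\bar Q\big(\tfrac{\cdot}{\la_j}\big),\ \psi_t\Big)\Big\|_{r<T-t}+\frac{\la_1}{T-t}+\sum_{j=2}^J\frac{\la_j}{\la_{j-1}}
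\end{equation}
tends to zero as $t\to T$. Here $\|(\e,\eta)\|^2=\int(\eta^2+\e_r^2+\e^2/r^2)\,rdr$. By \eqref{resolution}, every radial type II blow up of (NLW) is of this form. By \cite{JL2}, so is \emph{every} finite time blow up of a finite energy solution of (WM).

Blow up from smooth data was proved by Rodnianski and Sterbenz \cite{RS} for (WM) with $k\geq4$. Rapha\"el and Rodnianski \cite{RR} then found, for (WM) and (YM), an open set of well prepared data near $Q$ for which $\la\sim c_k(T-t)|\log(T-t)|^{-\frac1{2k-2}}$. For (YM) this law had been predicted by Bizo\'n, Ovchinnikov and Sigal \cite{BOS}. When $k=2$, other speeds occur at low regularity \cite{KSTym}, and so do several concentric bubbles \cite{JK,KP}. In the direction of rigidity, Jendrej, Yin and Zhao \cite{JYZ} showed for (WM) that the radiation left at the blow up time cannot be too regular. To our knowledge, the speed had not been determined from the smoothness of the data alone for any of these models with $k\geq2$.

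\subsection{Statement of the results}

Write $\La=r\pa_r$ and $|f|_m=\sum_{i\leq m}|\La^if|$. We call the data $(\psi_0,\psi_1)$ \emph{regular} if
\begin{equation}\label{regular}
\int_0^{r_0}\Big(\frac{|\psi_0-\psi_0(0)|_2^2}{r^2}+|\psi_1|_1^2\Big)dr<\infty\qquad\text{for all }r_0>0 .
\end{equation}
In each model, smooth data are regular. Let
\begin{equation}\label{cstar}
c_*=2\left(\frac{\int_0^\infty(\La Q)^2\,rdr}{(k-1)k^2\kappa_\infty^2}\right)^{\frac1{2k-2}} .
\end{equation}

\begin{theorem}[Universality of the blow up speed]\label{thm1}
Let $\psi$ be a finite energy solution of \eqref{eq} with regular data which blows up at time $T$ with $J$ bubbles. Assume one of the following:
\begin{itemize}
\item[(i)] the model is {\rm(WM)}, {\rm(YM)}, or {\rm(NLW)} with $N=6$, and $J\geq1$ is arbitrary;
\item[(ii)] the model is {\rm(NLW)} with $N\geq7$, and $J=1$.
\end{itemize}
Then
\begin{equation}\label{law}
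\la_1(t)=(c_*+o(1))\frac{T-t}{|\log(T-t)|^{\frac1{2k-2}}}\qquad\text{as }t\to T.
\end{equation}
For {\rm(NLW)} with $N=5$ and $J=1$, either \eqref{law} holds or $\la_1(t)=O((T-t)^{1+c})$ for a universal $c>0$.
\end{theorem}

\begin{theorem}[Existence in all dimensions $N\geq5$]\label{thm2}
Let $N\geq5$. There are radial $\mathcal C^\infty$ data, arbitrarily close to $(W,0)$ in $\dot H^1\times L^2$, for which the solution of \eqref{nlw} blows up in finite time, satisfies \eqref{resolution} with $J=1$, and obeys \eqref{conj} with $c_N=c_*$.
\end{theorem}

\noindent{\it Comments on the results.}

{\it 1. On the hypotheses.} By \cite{JL2}, the law \eqref{law} holds for every finite time singularity of (WM) arising from smooth finite energy data. By \cite{JL1}, it holds for every radial type II singularity with smooth data when $N=6$, and for those which stay close to the rescaled ground states when $N\geq7$. The examples of \cite{KSTym} show that finite energy alone is not enough.

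{\it 2. On excited regimes.} For wave maps with $k=1$, smooth data produce a sequence of faster speeds \cite{Jeong} besides the stable one of \cite{RR}. Theorem \ref{thm1} shows that for $k\geq2$ the outermost bubble has no such regimes. Classifications of speeds in other critical problems include \cite{MR} for the mass critical Schr\"odinger equation and \cite{KimMerle,JeongKim} for heat flows.

{\it 3. On the constant.} For (YM), \eqref{cstar} gives $c_*=\sqrt{2/3}$, the value predicted in \cite{BOS}. For (WM) it gives $c_*=2\big(\frac{\pi}{2(k-1)k^2\sin(\pi/k)}\big)^{\frac1{2k-2}}$.

{\it 4. What remains open.} We do not determine the inner scales $\la_2,\dots,\la_J$. For (NLW) with $N\neq6$ we treat only one bubble. For $N=5$ we do not analyze the second alternative; the solutions with $\la\sim(T-t)^4$ in \cite{J} suggest that it cannot be removed.

\subsection{Strategy of the proof}

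The difficulty is that the remainder is only known to be small in the energy norm, with no rate. The force which determines \eqref{law} has size $b^{2k}$, where $b=\la_1/(T-t)$. There is no time at which one could start a bootstrap as in \cite{RR,HR}.

\smallskip
{\bf step 1} The profile. Inside the light cone, \eqref{eq} has explicit self similar solutions, see \cite{Cote} for wave maps. We make them smooth at the cone by adding one explicit linear wave. This wave carries an energy flux of size $b^{2k}$. As in \cite{BOS,RR,HR}, the law comes from balancing this flux against the kinetic energy of the bubble, which has size $b^2$.

\smallskip
{\bf step 2} The remainder. We prove a weighted space time estimate whose constant does not depend on the history of the scales. We conjugate the free equation by a first order operator, in the spirit of \cite{RS,RR}, and use an $r^p$ multiplier of Dafermos and Rodnianski \cite{DR}. This controls incoming waves with a weight that grows with $r$. A compactness argument at the scale of each bubble then shows that the potential is negligible. No repulsivity is needed.

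\smallskip
{\bf step 3} The scales. A monotone functional controls the interactions of the bubbles and their deviation from self similar motion. It follows that either \eqref{law} holds or $b$ decays like a power of $T-t$. A Riccati inequality excludes the latter when $k\geq2$. Weighted sums of modulation parameters were used for multi-bubbles in \cite{DKM,JL1,JL2}. For Theorem \ref{thm2} we remove the unstable mode by the shooting argument of \cite{CMM,HR}.

\subsection{Notations}

Throughout, $J=1$ unless we are in case (i) of Theorem \ref{thm1}. Thus if $J\geq2$, then $k\geq2$ and $g'$ is locally Lipschitz. From now on $\Delta=\pa_{rr}+\frac1r\pa_r$, and
$$(f,h)=\int fh\,rdr,\qquad\langle f,h\rangle=\int fh\,\frac{dr}r,\qquad \|f\|^2=(f,f).$$
We set $\phi=\La Q$, $V=g'(Q)-k^2$ and $L=-\Delta+(k^2+V)/r^2$. Then $L\phi=0$ and $(\phi,\La\phi)=-\|\phi\|^2$. With $\bar k=\min(k,2)$, let
$$\Theta(y)=\min(y^k,y^{-k}),\qquad\bar\Theta(y)=\min(y^{\bar k},y^{-\bar k}),$$
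so that $|\phi|_m\lesssim\Theta$ and $|V|_1\lesssim\bar\Theta$. Fix $Z\in\mathcal C_c^\infty(0,\infty)$ with $\langle\phi,Z\rangle=1$. The self similar variables are
$$\s=-\log(T-t),\qquad\rho=\frac r{T-t},\qquad b_j=\frac{\la_j}{T-t},\qquad b=b_1.$$
On functions of time, a prime denotes $d/d\s$; thus $\pa_t\la_j=b_j'-b_j$. A subscript $j$ on $\phi,V,Z,\Theta,\bar\Theta$ means evaluation at $r/\la_j=\rho/b_j$. We fix a smooth nonincreasing $\chi(\rho)$, equal to $1$ for $\rho\leq\frac14$ and to $0$ for $\rho\geq\frac12$. Space integrals involving the solution are over $r<T-t$ unless otherwise stated.

Implicit constants depend only on the model and on $J$. In Sections \ref{sec2}--\ref{sec4}, $o(1)$ denotes a quantity bounded by a function of $\delta(t)$ which tends to zero with $\delta(t)$.

\section{Construction of the self similar profile}\label{sec2}

For a function $P(\rho)$ we have $(\Delta-\pa_{tt})P=r^{-2}\cA P$, where
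$$\cA=(1-\rho^2)\La^2-\rho^2\La=(R\pa_R)^2,\qquad R=\frac{2\rho}{1+\sqrt{1-\rho^2}} .$$
Hence $Q(R/b)$ solves \eqref{eq} for constant $b$, but it is singular at $\rho=1$. The function
$$H=R^{-k}+(R/4)^k=(2\rho)^{-k}\Big[\big(1+\sqrt{1-\rho^2}\big)^k+\big(1-\sqrt{1-\rho^2}\big)^k\Big]$$
solves $\cA H=k^2H$ and is smooth on $(0,1]$. We define
$$P_b=\chi\,\big[\bar Q(R/b)-\kappa_\infty b^kR^{-k}\big]+\kappa_\infty b^kH,\qquad \Phi_b=-b\pa_bP_b,$$
$$\cP=v_0+\sum_j\iota_jP_{b_j},\qquad\cQ(\rho)=v_0+\sum_j\iota_j\bar Q(\rho/b_j),\qquad\cR=\cA\cP-g(\cP).$$
The interaction of consecutive bubbles has size and sign
$$Y_j=\frac{2k^2|\kappa_0\kappa_\infty|}{\|\phi\|^2}\Big(\frac{b_j}{b_{j-1}}\Big)^k,\qquad\omega_j=\iota_j\iota_{j-1}\,{\rm sgn}(\kappa_0\kappa_\infty),\qquad 2\leq j\leq J.$$
We put $Y_1=Y_{J+1}=0$, $\omega_1=1$ and $f_j=Y_j/b_j$.

\begin{proposition}[Approximate self similar solution]\label{profile}
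If $b$ and the ratios $b_j/b_{j-1}$ are small, then on $0<\rho\leq1$
\begin{gather}
|P_{b_j}-\bar Q(\rho/b_j)|_2+|\Phi_{b_j}-\phi_j|_2\lesssim(b_j^2+\rho^2)\Theta_j,\label{P1}\\
|g'(\cP)-k^2-V_j|\,\Theta_j\lesssim\sum_{i\neq j}\Theta_i\Theta_j+(b_j^2+\rho^2)\Theta_j.\label{P2}
\end{gather}
Moreover,
\begin{gather}
\int_0^1|\cR|_1^2\,\frac{d\rho}{\rho^3}\lesssim\sum_jf_j^2+o(b^{2k}),\label{P3}\\
\iota_j\|\phi\|^{-2}\langle\cR,\chi\phi_j\rangle=-\omega_jY_j+o(Y_j)+O(Y_{j+1}+b^kb_j^k).\label{P4}
\end{gather}
\end{proposition}

\begin{proof}
{\bf step 1} Pointwise bounds. For $\rho\leq\frac14$ we have $P_b=\bar Q(R/b)+\kappa_\infty b^k(R/4)^k$, $R=\rho(1+O(\rho^2))$ and $(b\rho)^k\leq(b^2+\rho^2)\Theta(\rho/b)$. For $\rho\geq\frac14$ we have $P_b=\kappa_\infty b^kH+O(b^{k+2})$. These relations can be differentiated, and \eqref{P1} follows.

If $P$ is one of $\cP$, $\cQ(\rho)$, $\cQ(R)$, and $|h|\leq1$, then
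\begin{equation}\label{NL}
|g'(P+h)-g'(P)|\,\Theta_j\lesssim|h|\bar\Theta_j,\qquad|g'(P+h)-k^2|\lesssim\sum_i\bar\Theta_i+|h|^{\bar k/k}.
\end{equation}
This is clear when $g'$ is locally Lipschitz. Otherwise $N\geq7$, $J=1$ and $|P|$ is comparable to $\Theta_1$, and we use $\big||P+h|^{2/k}-|P|^{2/k}\big|\lesssim|h||P|^{2/k-1}$.

\smallskip
{\bf step 2} Interactions. Let $J\geq2$ and $I=g(\cQ)-\sum_ig(Q^i(\rho/b_i))$. We call \emph{zone $j$} the interval where $\Theta_j=\max_i\Theta_i$. There $\cQ=Q^j(\rho/b_j)+\sum_{i\neq j}\tau_i$, where $\tau_i$ is the difference between $Q^i(\rho/b_i)$ and its limit on the side of $b_j$. We have $|\tau_i|_1\lesssim\Theta_i$ and $g(Q^i(\rho/b_i))=k^2\tau_i+O(\tau_i^2)$. Therefore
\begin{equation}\label{I}
I=V_j\sum_{i\neq j}\tau_i+O\Big(\sum_{i\neq j}\Theta_i^2\Big)\qquad\text{in zone }j.
\end{equation}
Examining each zone, we also find $|g'(\cQ)-k^2-V_j|\lesssim\sum_{i\neq j}\Theta_i$ everywhere. With \eqref{P1} and \eqref{NL} this gives \eqref{P2}; for $J=1$ these two bounds suffice. Since $\La I=\sum_j\iota_j(g'(\cQ)-k^2-V_j)\phi_j$, we obtain $|I|_1\lesssim\sum_{i<l}\Theta_i\Theta_l$.

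For $i<l$, the product $\Theta_i\Theta_l$ equals $(b_l/b_i)^k$ on $[b_l,b_i]$ and decays with the power $2k$ on both sides. Hence $\int|I|_1^2\rho^{-3}d\rho\lesssim\sum f_j^2$. Moreover,
$$|I|\,\Theta_j\lesssim Y_j\Theta_j+(o(Y_j)+Y_{j+1})\sum_i\Theta_i .$$
For $y=\rho/b_j$ in a compact subset of $(0,\infty)$, \eqref{tails} and \eqref{I} give
$$I=\iota_{j-1}\kappa_0(b_j/b_{j-1})^ky^kV(y)+o(Y_j)+O(Y_{j+1}),$$
the first term being absent if $j=1$. Finally $V\phi=(\La^2-k^2)\phi$, so that
$$\langle y^kV,\phi\rangle=\big[y^k(\La\phi-k\phi)\big]_0^\infty=2k^2\kappa_\infty.$$
Thus $-I$ satisfies \eqref{P3} and \eqref{P4}. The same argument applies to $-I(R)$ on $\rho\leq\frac14$.

\smallskip
{\bf step 3} The remaining error. For $\rho\geq\frac14$ we have $|\cR|_1=o(b^k)$ and $|\phi_j|\lesssim b_j^k$. For $\rho\leq\frac14$ we have $\cP=\cQ(R)+h$ with $\cA h=k^2h$ and $|h|_1\lesssim(b\rho)^k$. So
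$$\cR+I(R)=-g(\cQ(R)+h)+g(\cQ(R))+k^2h,$$
and \eqref{NL} yields $|\cR+I(R)|_1\lesssim(b\rho)^k(\sum_i\bar\Theta_i+b\rho)$. As $k>1$, this contributes $o(b^{2k})$ to \eqref{P3}. As $\rho^k\Theta_j\leq b_j^k$, it contributes $O(b^kb_j^k)$ to \eqref{P4}.
\end{proof}

\section{The trapped regime}\label{sec3}

Let $\psi$ be a solution with regular data and let $T>0$. We say that $\psi$ is \emph{trapped} on a time interval if the quantity \eqref{delta} stays below a sufficiently small constant there. We do not require $T$ to be the blow up time. The interval starts at $t_0$, which corresponds to $\s_0$.

\subsection{Decomposition of the flow}

The Jacobian of $(\log b_i)_i\mapsto(\langle\psi-\cP,Z_j\rangle)_j$ is ${\rm diag}(\iota_j)+o(1)$. We may therefore change the scales by factors $1+O(\delta)$, and then choose numbers $\gamma_j$, so that
\begin{equation}\label{decomp}
\psi=\cP+\e,\qquad\xi:=\psi_t-\frac{\La\cP}{T-t}=\sum_j\iota_j\gamma_j\frac{\phi_j}{\la_j}+\eta,\qquad\langle\e,Z_j\rangle=\langle\eta,Z_j\rangle=0 .
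\end{equation}
The parameters $b_j,\gamma_j$ are $\mathcal C^1$ in time. Since $k>1$, we have $\frac{\la_j}{\la_i}\Theta(\frac{\la_j}{\la_i})=o(1)$ for $i\neq j$. So the linear system for the $\gamma_j$ is diagonally dominant, as is the system for the $b_j'$ obtained by differentiating $\langle\e,Z_j\rangle=0$. It follows that
\begin{equation}\label{rough}
\|(\e,\eta)\|+\sum_j(|\gamma_j|+|b_j'|+|\pa_t\la_j|)\lesssim\delta .
\end{equation}

Equation \eqref{eq} becomes
\begin{equation}\label{xi}
\xi_t=\Delta\e-\frac{g(\cP+\e)-g(\cP)}{r^2}+\frac{\cR}{r^2}+\sum_j\iota_jb_jb_j'\frac{\La\Phi_{b_j}}{\la_j^2}.
\end{equation}
With $\mu_j=-\iota_j\pa_t\gamma_j$, we obtain the system
\begin{equation}\label{system}
\e_t=\eta+F_1,\qquad\eta_t=\Delta\e-\frac{k^2+\sum_jV_j}{r^2}\,\e+\sum_j\mu_j\frac{\phi_j}{\la_j}+F_2,
\end{equation}
where
\begin{align*}
F_1&=\sum_j\frac{\iota_j}{\la_j}\big[(\gamma_j+b_j')\phi_j+b_j'(\Phi_{b_j}-\phi_j)\big],\\
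F_2&=\frac{\cR-\cN}{r^2}+\sum_j\frac{\iota_j}{\la_j^2}\big[b_jb_j'\La\Phi_{b_j}+\gamma_j(b_j'-b_j)(\phi_j+\La\phi_j)\big],\\
\cN&=g(\cP+\e)-g(\cP)-\Big(k^2+\sum_jV_j\Big)\e .
\end{align*}

\subsection{The weighted norms}

To a pair $(\e,\eta)$ we associate
$$z=\sqrt r\Big(\e_r-\frac{k\e}r\Big),\qquad\Omega=\sqrt r\Big(\eta_r-\frac{k\eta}r\Big)+z_r .$$
The function $\Omega$ measures the incoming part of the wave. We set
\begin{equation}\label{norms}
\cB=\int\Big[\frac1r\Big(\eta^2+\frac{|\e|_1^2}{r^2}\Big)+\Omega^2\Big]dr,\qquad\|F\|_*^2=\int\big(|F_1|_2^2+r^2|F_2|_1^2\big)\frac{dr}r,
\end{equation}
and $a=(T-t)\cB^{1/2}$. By Lemma \ref{persist}, $\cB$ is locally integrable in time. The Sobolev inequality in the variable $\log r$ gives
\begin{equation}\label{pointwise}
|\e|\lesssim\min(\delta,a\rho),\qquad\text{and clearly}\qquad\|(\e,\eta)\|\lesssim a .
\end{equation}
We also introduce corrected velocities $p_j$ and a total deviation $\cD$:
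$$p_j=\iota_j\frac{(\xi,\chi\phi_j)}{\la_j\|\phi\|^2},\qquad q_j=\frac{p_j^2}{b_j},\qquad\cD_0=\sum_j(p_j^2+q_j^2+f_j^2),\qquad\cD=\cD_0+a^2 .$$
Note that $|p_j|\lesssim\delta$. No smallness of $\cD$ is assumed.

\subsection{Modulation equations}

\begin{lemma}[Modulation equations]\label{mod}
There are functions $D_j,X_j\geq0$ of time such that
\begin{gather}
|\gamma_j-p_j|+|b_j'+p_j|\lesssim o(|p_j|)+D_j,\label{M1}\\
b_j(p_j'-p_j)=-\omega_jY_j+\Err_j,\label{M2}
\end{gather}
with
\begin{multline}\label{M3}
|\Err_j|\lesssim o(Y_j+p_j^2+b_j|p_j|)+Y_{j+1}+b^kb_j^k+(b_j+|p_j|+D_j)D_j\\
+\big(\sqrt{Y_j}+\sqrt{Y_{j+1}}\big)b_ja+b_j^{\bar k}a+X_j .
\end{multline}
They satisfy
\begin{equation}\label{M4}
D_j+D_j^2/b_j=o(\cD^{1/2}),\qquad X_j=o(b_ja),
\end{equation}
and, if $k\geq2$,
\begin{equation}\label{M5}
D_j\lesssim b_ja|\log b_j|^{1/2}+o\big(b_j+\sqrt{Y_j}+\sqrt{Y_{j+1}}\big),\qquad X_j\lesssim b_j^2a^2 .
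\end{equation}
Finally,
\begin{equation}\label{M6}
(T-t)^2\|F\|_*^2\lesssim\cD_0+o(a^2+b^{2k}).
\end{equation}
\end{lemma}

\begin{proof}
{\bf step 1} The velocities. Differentiating $\langle\e,Z_j\rangle=0$, and using \eqref{rough} and \eqref{pointwise}, we get
$$(T-t)\langle F_1,Z_j\rangle=\frac{\pa_t\la_j}{b_j}\langle\e,\La Z_j\rangle=o(a).$$
The function $(b_i^2+\rho^2)\Theta_i$ is $o(b_i)$ both in $L^\infty$ and in $L^2(d\rho/\rho)$. By \eqref{P1}, it follows that
\begin{equation}\label{gammab}
\sum_j\frac{|\gamma_j+b_j'|}{b_j}+(T-t)\|(F_1,0)\|_*=o\Big(a+\sum_i|b_i'|\Big).
\end{equation}
Define
$$n_j=\frac{(|\eta|,\Theta_j)}{\la_j},\qquad\pi_{ij}=\frac{(\Theta_i,\Theta_j)}{\la_i\la_j},\qquad D_j=n_j+|\gamma_j+b_j'|+\sum_{i\neq j}(|\gamma_i|+|b_i'|)\pi_{ij}.$$
Then \eqref{M1} follows from \eqref{decomp} and the definition of $p_j$.

For $i\neq j$ we have $k\geq2$, so $\pi_{ij}\lesssim\min(b_i/b_j,b_j/b_i)^{k-1}\lesssim\sqrt{Y_j}+\sqrt{Y_{j+1}}$. By Cauchy--Schwarz,
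$$n_j\lesssim b_ja\Big(\int_0^{1/b_j}y^3\Theta^2\,dy\Big)^{1/2}.$$
This is $O(b_j^{1/2}a)$ in all cases, and $O(b_ja|\log b_j|^{1/2})$ if $k\geq2$. With \eqref{rough} and \eqref{gammab}, we obtain the first bound of \eqref{M5}. We also obtain $D_j=o(a+\sum_i(|\gamma_i|+|b_i'|))$, hence $D_j=o(\cD^{1/2})$ by \eqref{M1}.

Next, split the integral $n_j$ at $r=y_0\la_j$ and use $\Theta(y)\leq y^{-3/2}$. This gives $n_j\lesssim b_jay_0^{1/2}+\|\eta\|y_0^{-1/2}$ for every $y_0>0$, so $n_j^2\lesssim\delta b_ja$. The squares of the other two terms of $D_j$ are bounded by $\delta|\gamma_j+b_j'|$ and $\delta^2(Y_j+Y_{j+1})$. The first bound of \eqref{M4} follows. In particular,
\begin{equation}\label{bprime}
|\gamma_j|+|b_j'|+\frac{\gamma_j^2+(b_j')^2}{b_j}\lesssim\cD_0^{1/2}+o(a).
\end{equation}

\smallskip
{\bf step 2} The source. We claim that $|\cN|_1=o(|\e|_1)$. We have $g'(\cP+h)-k^2-\sum V_j=o(1)$ uniformly for $|h|\lesssim\delta$, so we only need to consider the following part of $\La\cN$:
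$$(g'(\cP+\e)-g'(\cP))\La\cP-\e\sum_j\La V_j .$$
Where some $r/\la_j$ lies in a fixed compact subset of $(0,\infty)$, this is $o(|\e|)$, because $g$ is smooth near the corresponding values of $Q^j$. By \eqref{NL}, it is everywhere $O(|\e|\sum\bar\Theta_j)$. The claim follows. Now \eqref{M6} is a consequence of \eqref{P1}, \eqref{P3}, \eqref{gammab} and \eqref{bprime}.

\smallskip
{\bf step 3} The accelerations. Differentiating $p_j$ gives
$$\iota_j\|\phi\|^2b_jp_j'=(\xi_t,\chi\phi_j)-\frac{b_j'-b_j}{\la_j}\big(\xi,\chi(\phi_j+\La\phi_j)\big)+\frac{b_j}{\la_j}(\xi,\phi_j\La\chi).$$
Since $(\phi,\phi+\La\phi)=0$, the last two terms are bounded by $(|b_j'|+b_j)(o(|\gamma_j|)+CD_j)$. In the first term we insert \eqref{xi}. The contribution of $\cR$ is given by \eqref{P4}. The sum in \eqref{xi} contributes
$$-\iota_j(\|\phi\|^2+o(1))b_jb_j'+O(b_jD_j),$$
which by \eqref{M1} produces the term $b_jp_j$ of \eqref{M2}.

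Three terms containing $\e$ remain. As $L\phi=0$,
$$\big|\big(\Delta\e-r^{-2}(k^2+V_j)\e,\ \chi\phi_j\big)\big|\lesssim b_j^ka .$$
By \eqref{P2} and $|\e|\lesssim a\rho$,
$$\big|\big\langle(g'(\cP)-k^2-V_j)\e,\ \chi\phi_j\big\rangle\big|\lesssim\big(\sqrt{Y_j}+\sqrt{Y_{j+1}}\big)b_ja+b_j^{\bar k}a .$$
By \eqref{NL},
$$\big|\big\langle g(\cP+\e)-g(\cP)-g'(\cP)\e,\ \chi\phi_j\big\rangle\big|\lesssim X_j:=\langle\e^2,\bar\Theta_j\rangle .$$
This proves \eqref{M2} and \eqref{M3}. Since $\e^2\lesssim\delta a\rho$ and $\bar k>1$, we have $X_j\lesssim\delta b_ja$. If $k\geq2$, then $\bar\Theta_j\leq b_j^2/\rho^2$, so $X_j\lesssim b_j^2a^2$.
\end{proof}

\section{Space time bounds}\label{sec4}

Let $S\geq\s_0$ and assume that $\psi$ is trapped for $\s\in[\s_0,S+1]$. We use the weights
\begin{equation}\label{weight}
\vt=w\zeta^2,\qquad\zeta=\min\big(1,(S+1-\s)_+\big),\qquad0<w\leq1,\qquad0\leq w'\leq cw,
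\end{equation}
where $w(\s)$ is Lipschitz and $c\in(0,1)$ is a small constant fixed in Proposition \ref{main}. Let $\cE_0$ be the squared norm of an extension of $(\e,\eta)(t_0)$ in the space $X$ of the Appendix. It is finite by Lemma \ref{persist}.

\subsection{Control of the radiation}

\begin{proposition}[Weighted bound on the remainder]\label{rad}
There is $\cK<\infty$, depending on the solution and on $t_0$ but not on $S$ or $w$, such that
\begin{equation}\label{radest}
\int\vt a^2\,d\s\lesssim w(\s_0)\cK+\sup_{[S,S+1]}\delta^2+\int\vt\big(\cD_0+o(b^{2k})\big)d\s .
\end{equation}
If $J=1$, one can take $\cK=(T-t_0)\cE_0$.
\end{proposition}

\begin{proof}
{\bf step 1} Reduction to local norms. For a large $A$ with ${\rm supp}\,Z\subset(1/A,A)$, put
$$\cL_j=\int_{\la_j/A}^{A\la_j}|\e|_1^2\,\frac{dr}{r^3}.$$
Differentiating $\langle\eta,Z_j\rangle=0$ and multiplying by $\la_j$ gives a diagonally dominant system for the $\mu_j$. It yields
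\begin{equation}\label{mu}
\sum_j\mu_j^2\lesssim\sum_j\cL_j+\|F\|_*^2+o(\cB).
\end{equation}
We have $\|(0,\phi_j/\la_j)\|_*\lesssim1$ and $\|(0,V_j\e/r^2)\|_*^2\lesssim\cL_j+A^{-2}\cB$. The weight $\varpi=(T-t)\vt$ is nonincreasing, so Lemma \ref{free} applies to \eqref{system}. After fixing $A$ large, we get
\begin{equation}\label{red}
\int\varpi\cB\,dt\lesssim\varpi(t_0)\cE_0+\int\varpi\Big(\sum_j\cL_j+\|F\|_*^2\Big)dt .
\end{equation}

\smallskip
{\bf step 2} Estimate on a window. Let $\theta>0$. We claim that there are $M$ and $C_\theta$ with the following property, provided $\delta$ is small enough. If the window $I_*=\{|t-t_*|\leq2M\la_j(t_*)\}$ lies in the trapped interval, then
\begin{equation}\label{window}
\int_{|t-t_*|\leq M\la_j(t_*)}\cL_j\,dt\leq\int_{I_*}\big(C\theta\cB+C_\theta\|F\|_*^2\big)dt .
\end{equation}
By scaling, assume $\la_j(t_*)=1$. Then $\la_j=1+o(1)$ on $I_*$ by \eqref{rough}. Let $A'$ be given by Lemma \ref{ode} for $2A$ and $\theta$. Let $\varsigma(t)$ be a cutoff supported in $I_*$, equal to $1$ for $|t-t_*|\leq M$, with $|\varsigma_t|\lesssim1/M$. On $1/A'<r<A'$ we have
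$$(\varsigma\e)_t=\varsigma\eta+G_1,\qquad(\varsigma\eta)_t=-L(\varsigma\e)+\varsigma\mu_j\phi+G_2,$$
where
$$G_1=\varsigma_t\e+\varsigma F_1,\qquad G_2=\varsigma_t\eta+\varsigma F_2+o\Big(|\e|+\sum_i|\mu_i|\Big).$$
Also $\langle\e,Z\rangle=\langle\e,Z-Z_j\rangle=o(\cB^{1/2})$. Take the Fourier transform in $t$, apply Lemma \ref{ode} at each frequency, and use Plancherel's theorem and \eqref{mu}. This gives \eqref{window}, with the coefficient $C\theta+C(A')(M^{-2}+o(1))$ in front of $\cB$. It remains to take $M$ large and then $\delta$ small.

\smallskip
{\bf step 3} Summation. Integrate \eqref{window} against $\varpi(t_*)\,dt_*/(M\la_j(t_*))$, over those $t_*$ for which $I_*\subset\{t\geq t_0\}$ and $\varpi$ is positive and varies by a factor at most $2$ on $I_*$. By Fubini's theorem,
$$\int_{t\notin\Sigma_j\cup\Sigma_j'}\varpi\cL_j\,dt\leq\int\varpi\big(C\theta\cB+C_\theta\|F\|_*^2\big)dt,$$
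where $\Sigma_j=\{t-t_0\leq CM\la_j(t_0)\}$ and $\Sigma_j'=\{0<\zeta\leq CMb_j\}$. We fix $\theta$ so that the first term on the right is absorbed in \eqref{red}. This fixes $M$.

Since $(T-t)^2\cL_j\lesssim\delta^2/b_j^2$, the set $\Sigma_j'$ contributes at most $CM^2\sup_{[S,S+1]}\delta^2$. The set $\Sigma_j$ contributes at most $w(\s_0)$ times a finite constant, which we include in $\cK$. If $J=1$, we use $\cL_1\lesssim\la_1^{-1}\int|\e|_1^2r^{-2}dr$. The fixed time bound of Lemma \ref{free} and Gronwall's lemma then give
$$\int_{\Sigma_1}\cL_1\,dt\lesssim\cE_0+\int_{\Sigma_1}\|F\|_*^2\,dt .$$
Finally $\varpi\cB\,dt=\vt a^2d\s$. We insert \eqref{M6} and absorb the term $o(a^2)$.
\end{proof}

\subsection{Monotonicity for the scales}

\begin{lemma}[Monotone functional]\label{mono}
There is a function $\cG(\s)$ such that, for some $c_1>0$,
\begin{equation}\label{G}
\cG'\geq c_1\cD_0-o(\cD+b^{2k}),\qquad|\cG|\lesssim\delta\cD^{1/2},\qquad|\cG|\lesssim\cD+o(b^2).
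\end{equation}
If $J=1$, then $\cG=5p_1^2+p_1^3/b$.
\end{lemma}

\begin{proof}
By \eqref{M3} and \eqref{M4}, $\Err_j/b_j=o(\cD^{1/2}+b^k)$. Hence
$$p_j'=p_j-\omega_jf_j+o(\cD^{1/2}+b^k).$$
By \eqref{M1} and \eqref{M4}, $b_j'+p_j$ is both $o(\cD^{1/2})$ and $o(b_j^{1/2}\cD^{1/4})$. By \eqref{bprime}, the same two bounds hold for $b_jb_{j-1}'/b_{j-1}$. Consequently, up to errors $o(\cD+b^{2k})$,
\begin{align*}
G_j^1&:=\tfrac12p_j^2-\tfrac1k\omega_jY_j&&\text{has derivative}&&p_j^2,\\
G_j^2&:=p_jq_j&&\text{has derivative}&&q_j^2+3p_jq_j-3\omega_jq_jf_j,\\
G_j^3&:=p_jf_j+\tfrac1kY_j&&\text{has derivative}&&-\omega_jf_j^2-(k-1)q_jf_j .
\end{align*}
Set $\cG=\sum_j(10G_j^1+G_j^2+\alpha_jG_j^3)$, with $\alpha_j=-10$ if $\omega_j=1$ and $\alpha_j=1/k$ if $\omega_j=-1$. In both cases $f_j^2$ and the nonnegative product $q_jf_j$ have positive coefficients in $\cG'$. The form $10p_j^2+3p_jq_j+q_j^2$ is positive definite, and the first bound follows. The other two follow from $|p_j|\lesssim\delta$, from $Y_j=b_jf_j$, and from $b_j=o(b)$ for $j\geq2$.
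\end{proof}

\begin{proposition}[Main estimate]\label{main}
If the constant $c$ in \eqref{weight} is small enough, then
\begin{equation}\label{mainest}
c\int\vt\cD\,d\s+w(\s_0)\cG(\s_0)\leq Cw(\s_0)\cK+C\sup_{[S,S+1]}\delta^2+\int\big(\zeta^2w'\,o(b^2)+\vt\,o(b^{2k})\big)d\s .
\end{equation}
\end{proposition}

\begin{proof}
Multiply the first inequality of \eqref{G} by $\vt$, integrate by parts, and add a small multiple of \eqref{radest}. By the other two bounds of \eqref{G},
$$|\vt'\cG|\leq Cc\,\vt\cD+\zeta^2w'\,o(b^2)+Cc^{-1}\delta^2\,{\bf1}_{[S,S+1]} .$$
The first term is absorbed when $c$ is small.
\end{proof}

\subsection{The flux computation}

Let $E_\chi=\int\chi e\,rdr-JE(Q)$, and set
$$C_1=\tfrac12\|\phi\|^2,\qquad C_2=2k^24^{-k}\kappa_\infty^2 .$$

\begin{lemma}[Energy and flux]\label{flux}
In the trapped regime, $E_\chi=o(1)$ and
\begin{align}
E_\chi&=(C_1+o(1))b^2+O(b\cD^{1/2}+\cD),\label{E1}\\
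E_\chi'&=-(C_2+o(1))b^{2k}+O(b^k\cD^{1/2}+\cD).\label{E2}
\end{align}
\end{lemma}

\begin{proof}
In zone $j$ write $\psi=Q^j(r/\la_j)+h$. By \eqref{P1}, the energy norm of $h$ in this zone is $O(\sum_i\sqrt{Y_i}+\|(\e,0)\|)+o(b)$. Since $Q^j$ is stationary, the first variation of the static energy consists of terms at the ends of the zone and on ${\rm supp}\,\La\chi$. There $|\phi_j|\lesssim\sum_i\sqrt{Y_i}+b^k$. The energy of $Q^j(r/\la_j)$ outside the zone or in $\rho\geq\frac14$ is $O(\sum_iY_i+b^{2k})$. So the static part of $E_\chi$ is
$$O\Big(\sum_iY_i+\|(\e,0)\|^2\Big)+o(b^2).$$
By \eqref{decomp} and \eqref{P1}, $\|\sqrt\chi\,\psi_t\|=b\|\phi\|+o(b)+O(\sum|\gamma_j|+\|\eta\|)$. This proves that $E_\chi=o(1)$. As $Y_i\leq b\cD^{1/2}$, it also proves \eqref{E1}.

The local conservation of energy reads
$$E_\chi'=\int(\pa_\rho\chi)(\rho e-\psi_t\psi_r)\,rdr .$$
On ${\rm supp}\,\pa_\rho\chi$ we have $G(\psi)=(\frac{k^2}2+o(1))(\psi-v_0)^2$ and, in the energy norm,
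$$(\psi-v_0,\psi_t)=\iota_1\kappa_\infty b^k\Big(H,\frac{\La H}{T-t}\Big)+o(b^k)+O(\cD^{1/2}).$$
The leading term contributes
$$\frac{\kappa_\infty^2b^{2k}}2\int(\pa_\rho\chi)\big[k^2H^2-(R\pa_RH)^2\big]d\rho .$$
The bracket equals $4k^24^{-k}$, and \eqref{E2} follows.
\end{proof}

\section{Sharp description of the blow up}\label{sec5}

\subsection{A dichotomy}

\begin{proposition}\label{dicho}
Assume that $\psi$ is trapped on $[\s_0,\infty)$ and that $\delta\to0$. Then $\int^\infty\cD\,d\s<\infty$, and either \eqref{law} holds or $b=O(e^{-c\s/4})$. Moreover, let $\cK'=\cK+\max(0,-\cG(\s_0))$. There is a constant $C_3$, independent of the solution, such that \eqref{law} holds whenever $|E_\chi(\s_0)|>C_3\cK'$.
\end{proposition}

\begin{proof}
{\bf step 1} Integrability. Take $w=1$. Since $E_\chi$ is bounded, \eqref{E2} gives $\int\vt b^{2k}\lesssim1+\int\vt\cD$. We insert this into \eqref{mainest} and let $S\to\infty$. It follows that
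$$B(\s)=\int_\s^\infty b^{2k},\qquad U(\s)=\int_\s^\infty\cD,\qquad\cM=B+U$$
are finite. As $E_\chi\to0$, Lemma \ref{flux} yields
\begin{equation}\label{EB}
E_\chi=(C_2+o(1))B+O(\sqrt{BU}+U),\qquad|E_\chi|\lesssim\cM,\qquad b^2\lesssim\cM+\cD .
\end{equation}
Here and in the next step, $o(1)$ is uniformly small and tends to zero at infinity.

Now take $w(\s)=\min(1,e^{c(\s-\tau)})$ with $\tau\geq\s_0$. Let $S\to\infty$ in \eqref{mainest}, and use the last bound of \eqref{EB} for $\s\leq\tau$. We get
\begin{equation}\label{memory}
U(\tau)\lesssim\cK'e^{-c(\tau-\s_0)}+\int_{\s_0}^\tau e^{-c(\tau-\s)}o(\cM(\s))\,d\s+o(B(\tau)).
\end{equation}
From \eqref{EB} we also have
\begin{equation}\label{slow}
B(\tau)-B(\tau+1)\leq o(1)\int_\tau^{\tau+1}b^2=o(\cM(\tau)).
\end{equation}

\smallskip
{\bf step 2} The alternative. Put $\s_n=\s_0+n$ and $x_n=e^{cn/2}\cM(\s_n)$. Given a large constant $A_0$, call $n$ \emph{good} if $x_n\geq A_0\cK'$ and $x_n\geq x_m$ for all $m\leq n$. Since $\cM$ is nonincreasing, \eqref{memory} shows that for good $n$
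$$U(\s_n)\leq\big(CA_0^{-1}e^{-cn/2}+o(1)\big)\cM(\s_n).$$
Together with \eqref{slow}, this gives $\cM(\s_{n+1})\geq B(\s_{n+1})\geq e^{-c/2}\cM(\s_n)$. So $n+1$ is good as well.

If no integer is good, then $x_n<A_0\cK'$ for all $n$. By \eqref{EB} and \eqref{bprime},
$$\int_\s^{\s+1}\big(b^2+(b')^2\big)\lesssim\cM(\s)=O(e^{-c\s/2}),$$
and hence $b=O(e^{-c\s/4})$. If $|E_\chi(\s_0)|>C_3\cK'$ with $C_3$ large, then $0$ is good by \eqref{EB}.

\smallskip
{\bf step 3} The law. Suppose that some integer is good. Then all larger ones are, so $U=o(B)$ and $B(\s+1)\sim B(\s)$. The oscillation of $b$ on $[\s,\s+1]$ is $O(U^{1/2})=o(B^{1/2})$. Averaging \eqref{E1} and \eqref{EB} over this interval, we obtain $C_1b^2\sim C_2B$. Since $B'=-b^{2k}$, integration gives
$$b^{2-2k}\sim(k-1)\frac{C_2}{C_1}\,\s .$$
This is \eqref{law} with the constant \eqref{cstar}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

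The solution is trapped for $t$ close to $T$, so Proposition \ref{dicho} applies. This settles the case $N=5$. Let $k\geq2$, put $\ell_j=|\log b_j|$ and $\ell=\ell_1$, and assume for contradiction that
\begin{equation}\label{fast}
\ell(\s)\geq c\s/5\qquad\text{for large }\s .
\end{equation}

{\bf step 1} A Riccati inequality. Define
$$\nu_j=\frac{p_j}{b_j},\qquad m_1=1,\qquad m_j=m_{j-1}\Big(\frac{b_j}{b_{j-1}}\Big)^{1+\frac{\omega_j}2},\qquad\cW=\sum_jm_j\Big(\nu_j^2+\frac{Y_j}{b_j^2}\Big).$$
The exponents $1+\omega_j/2$ lie in $[\frac12,\frac32]$, so that
$$m_j=o(m_i)\ \text{ for }i<j,\qquad m_j\ell_j\lesssim\ell,\qquad m_jY_{j+1}/b_j^2=o(\cW).$$
Call a quantity \emph{negligible} if, for every $\theta>0$, its modulus is at most $\theta(1+\cW)+C_\theta a^2\ell$ for large $\s$. We write $\approx$ for equality up to a negligible quantity. If $h^2$ is negligible, so is $h\sqrt{1+\cW}$.

By \eqref{M5}, $m_jD_j^2/b_j^2\approx0$. By \eqref{M1} and \eqref{M3}, it follows that
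$$m_j(\ell_j'-\nu_j)^2\approx0,\qquad m_j\Err_j/b_j^2\approx0 .$$
Equation \eqref{M2} reads
$$\nu_j'=\nu_j+\nu_j\ell_j'-\omega_j\frac{Y_j}{b_j^2}+\frac{\Err_j}{b_j^2},$$
and for $j\geq2$ we have $m_j'/m_j=-(1+\frac{\omega_j}2)\ell_j'+O(\sum_{i<j}|\ell_i'|)$. For $j\geq2$ and $i<j$, both $m_j\nu_j$ and $m_j\nu_j\ell_i'$ are negligible. Hence
$$\nu_1'\approx\ell'+\nu_1^2,\qquad(m_j\nu_j)'\approx-\omega_jm_j\Big(\frac{\nu_j^2}2+\frac{Y_j}{b_j^2}\Big)\quad\text{for }j\geq2 .$$
Let
$$\cV=\frac1\ell\Big(\nu_1-\sum_{j\geq2}\omega_jm_j\nu_j\Big).$$
Then $|\cV|\lesssim\sqrt\cW/\ell$ and $(\ell')^2\lesssim1+\cW+a^2\ell$. As $\ell\to\infty$, we get $\cV\ell'\approx0$. We conclude that, for every $\theta>0$ and all large $\s$,
\begin{equation}\label{riccati}
\cV'\geq\frac{\ell'+\frac14\cW-\theta}\ell-C_\theta a^2 .
\end{equation}

\smallskip
{\bf step 2} Conclusion. In particular $\cV'\geq c_2\cV^2-C(1+a^2)$ for some $c_2>0$. The function $\cV$ is finite for all $\s$, and $a^2$ is integrable. Therefore $\cV$ is bounded from above, since a large positive value would force it to blow up within a unit of time. We integrate \eqref{riccati} and use \eqref{fast}:
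$$\log\ell(\s)\leq O(1)+\theta\int^\s\frac{d\s'}{\ell(\s')}\leq O(1)+\frac{5\theta}c\log\s .$$
For $\theta<c/5$ this contradicts \eqref{fast}. Hence \eqref{law} holds.\qed

\subsection{Proof of Theorem \ref{thm2}}

We work with (NLW) and recall the classical spectral properties of $L$, see \cite{Rey,JL1}. It has exactly one negative eigenvalue $-\nu^2$. Its normalized eigenfunction $\cY$ is such that $r^{-k}\cY$ is a smooth exponentially decaying function on $\RR^N$. Choose $Z$ so that in addition $\langle\cY,Z\rangle=0$. Then $\langle h,Z\rangle=0$ implies
\begin{equation}\label{coercive}
\|(h,0)\|^2\lesssim(Lh,h)+C(h,\cY)^2 .
\end{equation}

{\bf step 1} Choice of the data. In this step, norms are taken on the whole half-line. For $\beta>0$ small and $|s|\leq A_1\beta^2$, consider the data
$$\psi_0=Q+s\cY,\qquad\psi_1=\beta\phi+s\nu\cY .$$
They correspond to $\mathcal C^\infty$ data for \eqref{nlw}, and their energy is $E(Q)+O(\beta^2)$. As long as the solution is close to a rescaling of $Q$, write $\psi=Q(r/\tilde\la)+h$ with $\langle h,Z(\cdot/\tilde\la)\rangle=0$. Let $d=\|(h,\psi_t)\|$ and
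$$\alpha_\pm=\frac12\Big(\frac h{\tilde\la^2}\pm\frac{\psi_t}{\nu\tilde\la},\ \cY\big(\tfrac\cdot{\tilde\la}\big)\Big).$$
Then $\tilde\la(0)=1$, $\alpha_+(0)=s$ and $\alpha_-(0)=0$. We use $(\phi,\cY)=0$, $|\cY|\lesssim\Theta$ and \eqref{NL}, and then \eqref{coercive} with the conservation of energy. This gives
$$|\tilde\la_t|\lesssim d,\qquad\tilde\la\,\pa_t\alpha_\pm=\pm\nu\alpha_\pm+O(d^2),\qquad d^2\lesssim\beta^2+\alpha_+^2+\alpha_-^2 .$$
As long as $|\alpha_+|\leq2A_1\beta^2$, a continuity argument shows that $|\alpha_-|\lesssim\beta^2$ and $d\lesssim\beta$. For small $\beta$, the constants do not depend on $A_1$. Fix $A_1$ so large that $|\alpha_+|$ is strictly increasing whenever it equals $A_1\beta^2$.

Consider the set of $s$ for which $\alpha_+$ leaves $[-A_1\beta^2,A_1\beta^2]$ through its upper end during the life span $[0,T_+)$, and the corresponding set for the lower end. These sets are disjoint, relatively open, and each contains an endpoint. So for some $s$ there is no exit. For this solution,
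\begin{equation}\label{stay}
d(t)+|\tilde\la_t|\lesssim\beta\qquad\text{on }[0,T_+).
\end{equation}

\smallskip
{\bf step 2} Initial values. Fix $K>1$ and let $T$ satisfy $K^{-1}\leq\beta T\leq K$. In this step constants may depend on $K$, and $o(\cdot)$ refers to $\beta\to0$. Perform the decomposition \eqref{decomp} at $t_0=0$. By \eqref{P1}, for $r<T$,
$$\la_1=1+O(\beta^2),\qquad\gamma_1=\beta-T^{-1}+O(\beta^2),$$
$$|\e|_2\lesssim\beta^2(1+r^2)\Theta(r),\qquad|\eta|_1\lesssim\beta^2(1+r)\Theta(r).$$
Since $k\geq\frac32$, \eqref{hardy} gives $\cE_0\lesssim\beta^4|\log\beta|$, and $\|\eta\|=o(\beta)$. Therefore, at $\s=\s_0$,
\begin{equation}\label{initial}
\cK=o(\beta^2),\qquad b=T^{-1}+o(\beta),\qquad p_1=\beta-T^{-1}+o(\beta),\qquad E_\chi=(C_1+o(1))\beta^2 .
\end{equation}

\smallskip
{\bf step 3} Finite time blow up. Suppose that $T_+>K/\beta$, and take $T=K/\beta$. By \eqref{stay}, the solution is trapped on $[\s_0,\s_0+1]$ with $\delta\leq C\beta$, where $C$ does not depend on $K$. Proposition \ref{main} with $w=1$ and $S=\s_0$ gives $\cG(\s_0)\leq C\beta^2$ for small $\beta$, again with $C$ independent of $K$. On the other hand, by \eqref{initial},
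$$\cG(\s_0)\geq p_1^3/b=\big(K(1-K^{-1})^3+o(1)\big)\beta^2 .$$
This is impossible if $K$ is large and then $\beta$ is small. Hence $T_+\leq K/\beta$.

\smallskip
{\bf step 4} The speed. Now take $T=T_+$. By \eqref{stay}, the blow up is of type II, and \eqref{resolution} holds with $J=1$, $\iota_1=1$ and $\la_1$ comparable to $\tilde\la$. For $N\geq6$, Theorem \ref{thm1} completes the proof.

Let $N=5$. As $\tilde\la\to0$, \eqref{stay} implies $\tilde\la\lesssim\beta(T-t)$. So $\beta T\gtrsim1$, and the solution is trapped on all of $[0,T)$. By \eqref{initial}, $\cG(\s_0)=p_1^2(5+p_1/b)\geq0$ and $\cK'=o(E_\chi(\s_0))$. The last assertion of Proposition \ref{dicho} gives \eqref{law}, which is \eqref{conj} because $2k-2=N-4$.\qed

\appendix
\section{Linear estimates}

Let $X$ be the completion of $\mathcal C_c^\infty(0,\infty)^2$ for the norm
$$\|(\e,\eta)\|_X^2=\int_0^\infty\Big(r\Omega^2+\frac{z^2}r\Big)dr .$$
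Put $A_k=\pa_r-(k+\frac12)/r$, and let a tilde denote multiplication by $\sqrt r$. Then
$$z=A_k\tilde\e,\qquad\Omega=A_k(\tilde\eta+\pa_r\tilde\e)+(k+\tfrac12)\tilde\e/r^2 .$$
Hardy's inequality states that $\|(\La-m)f\|_{L^2(dr/r)}\geq|m|\|f\|_{L^2(dr/r)}$. We apply it to powers of $r$ times $\tilde\e$, and then to powers of $r$ times $\tilde\eta+\pa_r\tilde\e$. Since $k>1$, we obtain on the whole half-line
\begin{equation}\label{hardy}
\int\Big(\eta^2+\frac{|\e|_1^2}{r^2}\Big)dr\lesssim\|(\e,\eta)\|_X^2\lesssim\int\Big(|\eta|_1^2+\frac{|\e|_2^2}{r^2}\Big)dr,\qquad\cB\lesssim\int\Big(\Omega^2+\frac{z^2}{r^2}\Big)dr .
\end{equation}

\begin{lemma}[The free equation]\label{free}
Let $(\e,\eta)$ be a finite energy solution of
$$\e_t=\eta+F_1,\qquad\eta_t=\Delta\e-\frac{k^2}{r^2}\e+F_2$$
in $\{t_0\leq t\leq t_1,\ r<T-t\}$. Assume that its data are the restriction of an element of $X$ with squared norm $\cE_0$. Then, for every nonincreasing $\varpi\geq0$,
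$$\sup_t\varpi(t)\int\Big(\eta^2+\frac{|\e|_1^2}{r^2}\Big)dr+\int\varpi\cB\,dt\lesssim\varpi(t_0)\cE_0+\int\varpi\|F\|_*^2\,dt .$$
If $\|F\|_*\in L^2(t_0,t_1)$, the solution is at each time the restriction of an element of $X$.
\end{lemma}

\begin{proof}
Extend $F(t)$ to the half-line by a scale invariant extension operator. This changes $\|F\|_*$ by at most a constant factor. By finite speed of propagation, it suffices to work on the half-line. By density, we may assume that the data and the sources are smooth and compactly supported in $r>0$.

Let $c_k=(k+1)^2-\frac14$, $S_1=A_k\tilde F_1$ and $S_2=A_k\tilde F_2+\pa_rS_1$. Then
$$(\pa_t-\pa_r)\Omega=-c_kz/r^2+S_2,\qquad(\pa_t+\pa_r)z=\Omega+S_1 .$$
Multiply these equations by $2r\Omega$ and $2c_kz/r$, and add them. The cross terms cancel:
$$\frac d{dt}\int\Big(r\Omega^2+c_k\frac{z^2}r\Big)dr+\int\Big(\Omega^2+c_k\frac{z^2}{r^2}\Big)dr=2\int\Big(r\Omega S_2+c_k\frac zrS_1\Big)dr .$$
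We have $\int(S_1^2+r^2S_2^2)dr\lesssim\|F\|_*^2$. We apply Cauchy--Schwarz, multiply by $\varpi$, integrate in time and use \eqref{hardy}.
\end{proof}

\begin{lemma}[Propagation of regularity]\label{persist}
Let $\psi$ be a finite energy solution of \eqref{eq} with regular data, and let $v=\psi_0(0)$. At each time of existence, $(\psi-v,\psi_t)$ agrees on any bounded interval with an element of $X$. The quantity $\cB$ of this pair, computed on such an interval, is locally integrable in time. The same holds in the cone for the pair $(\e,\eta)$ of \eqref{decomp}.
\end{lemma}

\begin{proof}
The first assertion holds initially by \eqref{regular} and \eqref{hardy}. By Lemma \ref{free}, it suffices to bound the source $F_2=-(g(\psi)-k^2(\psi-v))/r^2$. We have
$$|g(\psi)-k^2(\psi-v)|_1\leq C|\psi-v|_1,$$
and $C$ is small where $\psi-v$ is small. On $r\geq r_0>0$, the contribution to $\|F\|_*$ is thus controlled by the energy norm.

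On a compact time interval, choose $r_0$ so that the energy norm of $(\psi-v,\psi_t)$ on $r<4r_0$ stays small. During a time $r_0$, the function $\psi-v$ then agrees on $r<r_0$ with a small solution. By the small data theory (see \cite{BCLPZ,JL2} and the references there), this solution is the limit of its Picard iterates. The iterates are small in the energy norm, hence in $L^\infty$. By Lemma \ref{free} and induction, $\int\cB\,dt$ is bounded uniformly along them. So the source has finite norm during this time, and we can repeat the argument.

The last assertion follows because the profiles in \eqref{decomp} satisfy \eqref{regular} and have finite $\cB$.
\end{proof}

\begin{lemma}[Estimate at fixed frequency]\label{ode}
Let $\theta>0$ and let $A$ be such that ${\rm supp}\,Z\subset(1/A,A)$. There is $A'>A$ with the following property. If $\omega\in\RR$, $\mu\in\mathbb C$, and
$$i\omega\e=\eta+G_1,\qquad i\omega\eta=-L\e+\mu\phi+G_2\qquad\text{on }I=(1/A',A'),$$
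then
$$\int_{1/A}^A|\e|_1^2\,\frac{dr}{r^3}\leq\theta\big(\cB_I+|\mu|^2\big)+A'\big(\|G_1\|_{H^1(I)}^2+\|G_2\|_{L^2(I)}^2+|\langle\e,Z\rangle|^2\big).$$
Here $\cB_I$ is the quantity $\cB$ of \eqref{norms}, computed on $I$ with squared moduli.
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $A'=n$ for which the left side equals $1$, the quantities $\cB_I$ and $\mu$ are bounded, $\langle\e,Z\rangle\to0$, and $(G_1,G_2)\to0$ locally in $H^1\times L^2$. We pass to a subsequence.

\smallskip
{\it Case $|\omega|\to\infty$.} The first equation gives $\e\to0$ in $L^2_{loc}$. The functions $h_\pm=\tilde\eta\pm\pa_r\tilde\e$ thus satisfy
$$(i\omega\mp\pa_r)h_\pm=\mu\tilde\phi+o(1)\qquad\text{in }L^2_{loc}(0,\infty).$$
By the Riemann--Lebesgue lemma, $|h_\pm|$ converge locally uniformly to constants. The integrals $\int_I|h_\pm|^2r^{-2}dr$ are bounded, and $r^{-2}$ is not integrable at $0$. So both constants vanish, and $\e\to0$ in $H^1_{loc}$. This is a contradiction.

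\smallskip
{\it Case $\omega$ bounded.} Now $\e$ is bounded in $H^2_{loc}$. In the limit we obtain $\e\neq0$ such that
$$(L-\omega^2)\e=\mu\phi,\qquad\langle\e,Z\rangle=0,$$
and the pair $(\e,i\omega\e)$ has finite $\cB$ on $(0,\infty)$. To reach a contradiction, it suffices to show that $\e$ is a multiple of $\phi$. Note that the finiteness of $\cB$ excludes the behavior $r^{-k}$ at the origin.

If $\omega=0$, we multiply the equation by $r\phi$ and integrate. The boundary terms are $O(\Theta|\e|_1)$. They tend to zero along suitable sequences of radii, because $\int|\e|_1^2r^{-3}dr<\infty$ and $k>1$. Hence $\mu=0$, and $\e$ is a multiple of $\phi$.

If $\omega\neq0$, then $h=\e+\mu\omega^{-2}\phi$ solves $Lh=\omega^2h$ and is regular at the origin. So it is a multiple of a real solution. At infinity,
$$\sqrt r\,h=c_+e^{i\omega r}+c_-e^{-i\omega r}+O(1/r)\qquad\text{with }|c_+|=|c_-|,$$
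and this expansion may be differentiated twice. It gives $\Omega=-2\omega^2c_+e^{i\omega r}+O(1/r)$. Since $\Omega\in L^2(dr)$, we have $c_+=0$. Therefore $h=0$, and $\e$ is again a multiple of $\phi$.
\end{proof}

\end{document}
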